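# Bounded Submodular Width Means Polynomial Time

Claude

*Autonomous unpublished manuscript*

### with an application to grounding epistemic logic programs

**Abstract.** Marx proved that constraint satisfaction, equivalently conjunctive query evaluation, is fixed-parameter tractable on hypergraphs of bounded submodular width. He left polynomial-time solvability open, and the best bound known is quasi-polynomial. We give a deterministic polynomial-time algorithm. Together with a hardness theorem of Lanzinger, this determines the polynomial-time hypergraph classes for unbounded arity, assuming FPT ≠ W[1]. We also obtain approximate counting in polynomial time, fixed-parameter exact counting, and a near-linear relation between submodular and adaptive width. Finally, we identify the rule-body structures that allow efficient grounding of answer set and epistemic logic programs.

## 1. Introduction

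Eiter, Fichte, Hecher and Woltran [5] showed that variables raise the complexity of world-view existence for epistemic logic programs. It goes from $\Sigma_3^p$ to $\Sigma_4^p$ for bounded arity, and to $\mathrm{NEXP}^{\Sigma_2^p}$ in general. They close by asking about structural restrictions such as fractional hypertree width.

A rule body is a conjunctive query, that is, a constraint satisfaction problem (CSP) whose relations are lists of tuples. Behind their question therefore lies an older one:

> For which classes $\mathcal H$ of hypergraphs is CSP($\mathcal H$) solvable in polynomial time?

### Previous results

Write adw, subw and fhw for adaptive, submodular and fractional hypertree width. They satisfy $\mathrm{adw}\le\mathrm{subw}\le\mathrm{fhw}$.

* For bounded arity the answer is bounded treewidth, assuming FPT ≠ W[1] (Grohe [7]).
* For unbounded arity, the most general known sufficient condition is bounded fhw (Grohe and Marx [8], Marx [15]).
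* Marx [17] proved that bounded subw gives running time $f(H)\|I\|^{O(1)}$, and that $\mathrm{subw}=O(\mathrm{adw}^4)$. Some classes have bounded subw and unbounded fhw [16]. He called them the "gray zone" and left their polynomial-time solvability open. Later algorithms [1, 2] improve the exponent for a fixed query.
* Lanzinger [13] recently obtained time $\|I\|^{(\log\|I\|)^{1+o(1)}}$ for bounded subw. He showed that the gray zone is empty for bounded incidence degeneracy or bounded independence number, and proposed the general gray zone as a possible source of NP-intermediate problems.

We quote two lower bounds. The proof of our main theorem uses neither.

**Fact A** (Lanzinger [13]). If $\mathcal H$ is recursively enumerable and has unbounded subw, then CSP($\mathcal H$), parameterized by the size of the hypergraph, is W[1]-hard. (Marx [17] had proved intractability under the Exponential Time Hypothesis, which we do not use.)

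**Fact B** (Berkholz and Vinall-Smeeth [3]). There is $c>0$ such that every join query with hypergraph $H$ has arbitrarily large databases $B$ on which every $\{\cup,\times\}$-circuit for the answer set has size at least $\|B\|^{c\,\mathrm{subw}(H)^{1/4}}$.

### New results

Let $I$ be a CSP instance with hypergraph $H$ and at most $N\ge2$ tuples per relation. Put $k=\max\{2,\mathrm{adw}(H)\}$.

**Theorem 1.** A deterministic algorithm decides $I$, and constructs a $\{\cup,\times\}$-circuit for its set of solutions, in time
$$N^{O(k\log k)}\cdot\|I\|^{O(1)}.$$
The implied constants are absolute. The algorithm is given neither $k$ nor a decomposition.

So the whole gray zone lies in P.

**Corollary 2.** Assume FPT ≠ W[1]. For a recursively enumerable class $\mathcal H$, the following are equivalent:

1. CSP($\mathcal H$) is in P.
2. CSP($\mathcal H$) is fixed-parameter tractable.
3. $\mathcal H$ has bounded submodular width.

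Unconditionally, and for every class, (3) is equivalent to the existence of polynomial-size $\{\cup,\times\}$-circuits for the solution sets.

*Proof.* Combine Theorem 1 with Facts A and B. ∎

**Theorem 3.**

(a) For fixed $k$, the projection of the solution set onto any given set of variables can be enumerated with polynomial delay. Its size has a fully polynomial randomized approximation scheme (FPRAS).

(b) $\mathrm{subw}(H)=O(k\log k)$.

(c) The solutions can be counted exactly in time $f(H)\,N^{O(k\log k)}\|I\|^{O(1)}$, with $f$ computable.

An FPRAS was known for bounded fhw, while bounded adw was known to give a fixed-parameter approximation scheme [6]. Part (b) improves Marx's quartic bound. Part (c) answers a question listed as open in [12, 13].

**Theorem 4** (stated precisely in Section 8). An epistemic logic program whose rule bodies have bounded width can be grounded, preserving its world views, in time polynomial in its size and in the number of relevant ground atoms, literals and heads. This holds for unbounded arity, and even when there are exponentially many relevant rule instances.

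### Idea of the proof

From $H$ alone we build a binary tree of logarithmic depth, with a one-parameter family of separators at each node. The relations define a likelihood for assignments to a separator. For each solution, its restriction to a typical separator has inverse-polynomial likelihood. Only polynomially many assignments can be that likely.

Two obstacles remain, and either would make the recursion quasi-polynomial. The boundary of a subproblem collects pieces of logarithmically many separators. Also, naming those separators takes about $\log^2|E|$ bits. Our main lemma (Section 5) removes both. It shows that the separators can be chosen along a walk in a constant-degree expander so that their costs never pile up.

Several ingredients come from earlier work. The separator LP and region growing follow [11, 14]. The minimax bound of Lemma 5 is essentially in [13]. The ordering in Lemma 7 adapts Marx's rounding argument [17, Section 5]. Keeping only likely tuples is in the spirit of PANDAExpress [2]. We prove the versions we need.

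## 2. Conventions

Let $H=(V,E)$ and $m=|E|$. Edges are nonempty and cover $V$. Two vertices are *adjacent* if they share an edge, and paths refer to this adjacency.

An instance gives, for each $e\in E$, a set $R_e$ of assignments to $e$. A *solution* is an assignment $x$ to $V$ with $x|_e\in R_e$ for all $e$. We assume that all $R_e$ are nonempty. We also assume that $H$ is connected, since components can be treated separately.

A *polymatroid* is a monotone submodular function $\varphi$ on subsets of $V$ with $\varphi(\emptyset)=0$. It is *edge-dominated* if $\varphi(e)\le1$ for all $e\in E$. Its *width* is the minimum, over tree decompositions of $H$, of the largest value of $\varphi$ on a bag. Then $\mathrm{subw}(H)$ is the supremum of the widths of edge-dominated polymatroids. Restricting to modular functions $\mu(X)=\sum_{v\in X}\mu(v)$ gives $\mathrm{adw}(H)$.

A $\{\cup,\times\}$-*circuit* computes sets of assignments. Its inputs are the singletons $\{v\mapsto a\}$, the empty set, and the set containing only the empty assignment. Unions combine sets over the same variables. Products combine sets over disjoint variables.

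We extend weight functions to sets by summation. For $s:E\to\mathbb R_{\ge0}$ put
$$|s|=s(E),\qquad y_s(v)=\sum_{e\ni v}s(e).$$
The *length* of a path is the sum of $y_s$ over its vertices. Let $d_s(e,e')$ be the least length of a path, with at least one vertex, that starts in $e$ and ends in $e'$. This function is symmetric. It satisfies the triangle inequality because edges are cliques. Note that $d_s(e,e)$ may be positive.

## 3. Sliding separators

In this section $\gamma$ is a rational probability distribution on $E$.

**Lemma 5.** In polynomial time one can find $s$ with $|s|\le k$ and
$$\sum_{e,e'}\gamma(e)\gamma(e')\min\{1,d_s(e,e')\}\ge\tfrac12. \tag{1}$$

*Proof.* Minimizing $|s|$ subject to (1) is a linear program with a shortest-path separation oracle. It remains to bound its optimum.

Call $S\subseteq V$ *balanced* if, for each component of $H-S$, the edges meeting that component have $\gamma$-mass at most $1/2$. Every tree decomposition has a balanced bag. To find it, place each mass $\gamma(e)$ on a node whose bag contains $e$, and take a node whose removal leaves subtrees of mass at most $1/2$.

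Hence for every edge-dominated modular $\mu$, some balanced $S$ has $\mu(S)\le k$. By the minimax theorem there is a random balanced $S$ with $\mathbb E\,\mu(S)\le k$ for all such $\mu$. By LP duality there is $s$ with $|s|\le k$ and $y_s(v)\ge\Pr[v\in S]$ for all $v$.

Say that $S$ *separates* $e$ and $e'$ if no component of $H-S$ meets both. In that case $S$ meets every path from $e$ to $e'$. Therefore
$$\min\{1,d_s(e,e')\}\ge\Pr[S\text{ separates }e,e'].$$
An edge meets at most one component of $H-S$. So each balanced $S$ separates two independent $\gamma$-random edges with probability at least $1/2$. This gives (1). ∎

**Lemma 6.** In polynomial time one can find $A,B\subseteq E$ and $s$ such that:

* $\gamma(A),\gamma(B)\ge1/12$;
* $d_s(e,e')\ge1$ for all $e\in A$ and $e'\in B$;
* $|s|=O(k\log k)$, and every $s(e)$ is a positive multiple of $1/m$.

*Proof.* Rounding the weights up to positive multiples of $1/m$ adds at most 1 to $|s|$, so we ignore that requirement. If some edge has $\gamma(e)\ge1/12$, take $A=B=\{e\}$ and let $s$ be the indicator of $e$.

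Otherwise take $s$ from Lemma 5 and write $d=d_s$. Set
$$\rho=\tfrac1{16},\qquad \sigma=\max\{2,\lceil|s|\rceil\},\qquad \eta=\frac{\rho}{8\sigma}.$$
Let $n_0\ge4$ be the least integer with $(25/24)^{n_0}>1+1/\eta$, and put $\xi=\rho/n_0$. Then $1/\xi=O(\log k)$. Define $\mathrm{Ball}(c,r)=\{c\}\cup\{e:d(c,e)\le r\}$. Distances are always taken in the whole of $H$.

While edges remain, pick a remaining edge $c$ and do the following.

* Suppose no $e\in E$ has $\rho/4<d(c,e)\le\rho/2$. Remove the remaining edges of $\mathrm{Ball}(c,\rho/4)$ and call them a *cluster*.
* Otherwise call $c$ *thick*. Let $M_i$ be the $\gamma$-mass of the remaining edges in $\mathrm{Ball}(c,\rho+i\xi)$. By the choice of $n_0$, some $0\le i<n_0$ satisfies $M_{i+1}-M_i\le(M_i+\eta)/24$. Remove the remaining edges of the $i$-th ball as a cluster. Then discard what remains of the $(i+1)$-st ball.

Edges in different clusters are at distance more than $\xi$.

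Next we bound the discarded mass. Thick centers are at distance more than $\rho$ from one another, so their sets $\{e:d(c,e)\le\rho/2\}$ are disjoint. From each thick $c$ there starts a chordless shortest path of length in $(\rho/4,\rho/2]$. An edge contains at most two vertices of this path. So the edges meeting it have $s$-weight at least $\rho/8$, and all of them are within distance $\rho/2$ of $c$. Thus there are at most $1/\eta$ thick centers, and the discarded mass is at most $(1+1)/24=1/12$.

In a cluster $C$ with at least two edges, all distances, including self-distances, are at most $4\rho=1/4$. Then (1) gives $1/2\le1-\frac34\gamma(C)^2$, so $\gamma(C)\le5/6$. One-edge clusters have mass below $1/12$.

If some cluster has mass at least $1/12$, let it be $A$. Otherwise add clusters to $A$ until its mass first reaches $1/12$. In both cases the other clusters form a set $B$ of mass at least $1/12$. Finally, replace $s$ by $s/\xi$. ∎

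Fix these $A,B,s$ and write $y=y_s$.

**Lemma 7.** In polynomial time one can find a linear order $<$ on $V$ and closed intervals $J(v)$ such that:

(a) $J(v)$ has length at most $20y(v)$.

(b) If $v'<v$ are adjacent, then $J(v)\subseteq J(v')$.

(c) If $v$ lies in an edge of $A$, then $0\in J(v)$. If $v$ lies in an edge of $B$, then $J(v)$ contains a point $\ge1$.

*Proof.* Let $\mathrm{dist}(v)$ be the least length of a path that starts in an edge of $A$ and ends at $v$. Put $J_0(v)=[\mathrm{dist}(v)-y(v),\ \mathrm{dist}(v)]$. These intervals satisfy (c). For adjacent $v,v'$ they intersect, because $\mathrm{dist}(v)-y(v)\le\mathrm{dist}(v')$ and vice versa.

Let $r=r(v)$ be the integer power of two with $y(v)\le r<2y(v)$. Let $q=q(v)=\lfloor\min J_0(v)/r\rfloor$. Then $J_0(v)\subseteq[qr,(q+2)r)$. Define
$$J(v)=\begin{cases}[(q-4)r,\ (q+6)r]&\text{if $q$ is even,}\\ [(q-3)r,\ (q+5)r]&\text{if $q$ is odd.}\end{cases}$$
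Properties (a) and (c) follow. Order the vertices by decreasing $r$, then with even $q$ before odd $q$, and then arbitrarily.

For (b), let $r',q'$ be the parameters of $v'$, and pick $a\in J_0(v)\cap J_0(v')$.

* If $r'=r$, then $|q-q'|\le1$. So either $q=q'$, or $q'$ is even and $q=q'\pm1$. Both cases give the inclusion.
* If $r'\ge2r$, then $J(v)\subseteq[a-6r,a+6r]\subseteq[a-3r',a+3r']\subseteq J(v')$. ∎

### Thresholds

Put $\varepsilon=23/24$. Fix an integer $Q$ such that $\beta=1+1/Q$ satisfies $\beta^5\varepsilon<1$. Let $Z=\{0,\dots,|Z|-1\}$, where $|Z|$ is the least square that is at least $m$.

A *coarse index* $b\in\{0,\dots,Q-1\}$ and a *fine index* $z\in Z$ determine the threshold
$$\theta=\frac{b+z/|Z|}{Q}\in[0,1).$$
Partition $V$ into $V^0(b,z)$, $S(b,z)$ and $V^1(b,z)$, according to whether $J(v)$ lies left of $\theta$, contains $\theta$, or lies right of $\theta$. Put
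$$F^0=E\setminus B,\qquad F^1=E\setminus A,\qquad \overline V^c(b)=\bigcup_zV^c(b,z).$$
The following properties hold. Probabilities refer to uniform $b$ and $z$.

* **(S1)** No edge meets both $V^0(b,z)$ and $V^1(b,z)$.
* **(S2)** If $v\in S(b,z)$ and $v'<v$ is adjacent to $v$, then $v'\in S(b,z)$.
* **(S3)** $\Pr[v\in S(b,z)]\le21y(v)$.
* **(S4)** Every edge meeting $V^c(b,z)$ belongs to $F^c$, and $\gamma(F^c)\le11/12$.
* **(S5)** $\Pr[v\in\overline V^0(b)]+\Pr[v\in\overline V^1(b)]\le\beta$.

Properties (S1) and (S2) follow from Lemma 7(b), and (S4) from Lemma 7(c). Property (S3) follows from Lemma 7(a), since the spacing of the thresholds is at most $1/m\le y(v)$. For (S5), if $v$ lies in both sets, then $J(v)\subseteq[b/Q,(b+1)/Q)$. This holds for at most one $b$.

## 4. The hierarchy

Let $D=O(\log 2m)$ be the least integer with $\varepsilon^{-D}>23m$. The *nodes* are the binary strings of length at most $D$, viewed as a complete binary tree. For a node $t=c_0c_1\cdots c_{d-1}$ of depth $|t|=d$, let $t_j$ be its prefix of length $j$.

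We define edge weights $\gamma_u$ from the root down. At the root, every edge has weight $1/m$. At an inner node $u$, apply Section 3 to $\gamma_u/|\gamma_u|$ to obtain $s_u,y_u,<_u,S_u,V_u^c,F_u^c$. For its children, set
$$\gamma_{uc}=\varepsilon^{-1}\gamma_u\mathbf 1_{F^c_u}+s_u/|s_u|\qquad(c=0,1).$$
All these weights have polynomial bit length, so the construction takes polynomial time. It depends only on $H$. Put
$$w=\max_u|s_u|=O(k\log k).$$

By (S4), $|\gamma_{uc}|\le\frac{22}{23}|\gamma_u|+1$. Hence $|\gamma_t|\le23$ for every $t$. For $j<d=|t|$ let
$$F(j,t)=\bigcap_{j<i<d}F_{t_i}^{c_i}.$$
On this set, $\gamma_t\ge\varepsilon^{-(d-j-1)}s_{t_j}/w$. Therefore
$$s_{t_j}(F(j,t))\le24\,w\,\varepsilon^{d-j}. \tag{2}$$
Similarly, if $t$ is a leaf, then
$$\bigcap_{i<D}F_{t_i}^{c_i}=\emptyset, \tag{3}$$
because an edge in this set would have $\gamma_t(e)\ge\varepsilon^{-D}/m>23$.

### Positions

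We use a standard fact about expanders. For each fixed $\lambda>0$ and any square number of vertices, one can construct in polynomial time an undirected regular multigraph of constant degree whose random-walk matrix $T$ has all nontrivial eigenvalues in $[-\lambda,\lambda]$. Powers of the Margulis–Gabber–Galil graphs have this property [9, Section 8].

Fix such a graph on $Z$, for an absolute constant $\lambda$ chosen in Section 5. For $g:Z\to[0,C]$ and $a>0$, Chebyshev's inequality gives
$$\Pr_z\big[(T^rg)(z)>\mathbb Eg+a\big]\le C^2\lambda^{2r}/a^2. \tag{4}$$

A *position* $p$ consists of a node $t$ of depth $d$ and a sequence
$$(z_0,b_0,z_1,b_1,\dots,b_{d-1},z_d),$$
where $z_0,\dots,z_d$ is a walk in the expander and the $b_i$ are coarse indices. At an inner node, a *move* appends a pair $(b_d,z_{d+1})$. It produces two positions $p_0,p_1$, one at each child, with the same sequence.

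Each position has a constant number of moves, and the depth is logarithmic. So **the number of positions is polynomial in $m$**, with an absolute exponent.

For a position $p$, abbreviate $S_i=S_{t_i}(b_i,z_i)$ and $V_i=V_{t_i}^{c_i}(b_i,z_i)$. Define
$$U(p)=\bigcap_{i<d}V_i,\qquad W_j(p)=S_j\cap\bigcap_{j<i<d}V_i,\qquad W(p)=\bigcup_{j<d}W_j(p).$$
Think of $U(p)$ as the variables still to be assigned, and of $W(p)$ as the variables whose values are remembered.

The sets $U(p),W_0(p),\dots,W_{d-1}(p)$ are pairwise disjoint. At the root, $U=V$ and $W=\emptyset$. At a leaf, $U=\emptyset$ by (S4) and (3). A move with separator $S=S_t(b_d,z_d)$ satisfies
$$U(p)=(U(p)\cap S)\sqcup U(p_0)\sqcup U(p_1),\qquad W(p_c)=S\cup\big(W(p)\cap V_t^c(b_d,z_d)\big). \tag{5}$$

The *list* of $p$ enumerates $W(p)$ in the order $W_{d-1}(p),\dots,W_0(p)$, with each $W_j(p)$ sorted by $<_{t_j}$.

**Lemma 8.**

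(a) Every edge meeting $U(p)$ is contained in $U(p)\cup W(p)$.

(b) If $v\in W_j(p)$ and $v'<_{t_j}v$ is adjacent to $v$, then $v'$ occurs in the list before $v$.

*Proof.* (a) Let $v'$ be adjacent to $v\in U(p)$. By (S1), $v'\in S_i\cup V_i$ for all $i$. If $v'$ lies in no $S_i$, then $v'\in U(p)$. Otherwise $v'\in W_i(p)$ for the last $i$ with $v'\in S_i$.

(b) By (S2), $v'\in S_j$. By (S1), $v'\in S_i\cup V_i$ for all $i>j$. Hence $v'\in W_i(p)$ for the last $i\ge j$ with $v'\in S_i$. ∎

## 5. The steering lemma

A *cost system* consists of numbers $h_{u,e}(v)\ge0$, for inner nodes $u$, edges $e$ and vertices $v\in e$, such that $\sum_{v\in e}h_{u,e}(v)\le1$. It defines vertex costs and loads:
$$\ell_u(v)=\sum_{e\ni v}\frac{s_u(e)}{y_u(v)}\,h_{u,e}(v),\qquad \mathrm{load}(p)=\sum_{j<d}\ell_{t_j}(W_j(p)).$$
Exchanging the order of summation gives, for every $X\subseteq V$,
$$\sum_{v\in X}y_u(v)\ell_u(v)\le s_u(\{e:e\cap X\ne\emptyset\}). \tag{6}$$

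A *plan* chooses a position at the root and then, from the top down, one move at each inner node. It thereby assigns a position to every node.

**Lemma 9 (Steering).** There is an absolute integer constant $C_0$ such that every cost system has a plan in which every position has load at most $L:=\lceil C_0w\rceil$.

Only the existence of the plan is needed, because the algorithm will try all positions.

*Proof.* Choose absolute constants in the following order:

* $\delta=(\beta-1)/(\beta+1)$ and $C=12/\delta$;
* an integer $r_0\ge1$ with $2\sum_{r\ge r_0}(\beta^5\varepsilon)^r\le\delta$;
* $\lambda>0$ with $C^2\sum_{r\ge1}(2\lambda/\varepsilon)^{2r}\le\delta/12$ and $4\lambda^2/\delta^2\le\delta/12$;
* $K=2\big(C+2r_0C+4\beta/(\beta-1)\big)$.

Divide all costs $\ell_u$ by $21\cdot24\,Qw$. It suffices to find a plan with loads at most $K$ in these units. Write $a_j(p)=\ell_{t_j}(W_j(p))$. For fixed $j$, this quantity cannot increase when $p$ is extended.

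**Step 1: average costs decay.** For $j<|t|$, let $X(j,t)$ be the set of vertices all of whose edges lie in $F(j,t)$. Define
$$f_{j,t}(z)=\sum_b\ell_{t_j}\big(S_{t_j}(b,z)\cap X(j,t)\big),\qquad g_{j,t}=\min\{C,f_{j,t}\}.$$
By (S4), every position $p$ at $t$ satisfies $a_j(p)\le f_{j,t}(z_j)$. By (S3), (6) and (2),
$$\mathbb E_z\,f_{j,t}(z)\le\varepsilon^{|t|-j}. \tag{7}$$
For an inner node $u$, write $f_u(z)=\sum_b\ell_u(S_u(b,z))$. This equals $f_{|u|,u0}(z)$, so $\mathbb Ef_u\le1$.

**Step 2: few fine indices are bad.** Define $\mathrm{Bad}(u)\subseteq Z$ from the leaves up. It is empty at a leaf. At an inner node $u$ of depth $j$, it contains $z$ if at least one of the following holds:

1. $f_u(z)>C$.
2. $(T^rg_{j+r,t})(z)>2\varepsilon^r$ for some $r\ge1$ and some descendant $t$ of $u$ of depth $j+2r$.
3. A random step from $z$ enters $\mathrm{Bad}(u0)\cup\mathrm{Bad}(u1)$ with probability more than $\delta$.

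We show by induction that $\mathrm{Bad}(u)$ has density at most $\delta/4$.

Condition 1 has probability at most $1/C=\delta/12$, by Markov's inequality. For condition 2 there are at most $4^r$ choices of $t$ for each $r$. By (4) and (7), its probability is at most $\sum_r4^rC^2(\lambda/\varepsilon)^{2r}\le\delta/12$. In condition 3 the union has density at most $\delta/2$. By (4), that condition has probability at most $4\lambda^2/\delta^2\le\delta/12$.

**Step 3: a potential.** Let $t$ have depth $d$, and let $r_0\le r\le d/2$. For a position $p$ at $t$, define the *penalty*
$$Y_{t,r}(p)=\frac{\beta^r}{K}\Big(\sum_{i<d-2r}a_i(p)\Big)\,g_{d-r,t}(z_{d-r}).$$
It is large when old cost and cost from level $d-r$ both survive to $t$.

Now let $p$ be a position at a node $u$ of depth $j$, and let $t$ lie in the subtree of $u$, possibly with $t=u$. Write $\mathbb E[Y_{t,r}\mid p]$ for the expected penalty when $p$ is extended to $t$ by random moves. In these moves the $b_i$ are independent and uniform, and the $z_i$ follow the random walk independently of the $b_i$. Put
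$$\Phi(p)=\sum_{t,r}\beta^{|t|-j}\,\mathbb E[Y_{t,r}\mid p],$$
where the sum ranges over $t$ in the subtree of $u$ and $r\ge r_0$ with $0\le|t|-2r<j$.

Call $p$ *good* if $\Phi(p)\le1$ and $z_j\notin\mathrm{Bad}(u)$. At the root the sum is empty, so a good root position exists. The next two claims complete the proof by induction on depth.

**Claim 1.** If $p$ and all its prefixes are good, then $\mathrm{load}(p)\le K$.

Let $p$ be at a node $t$ of depth $d$, and write $a_j=a_j(p)$. Since $z_j\notin\mathrm{Bad}(t_j)$, we have $a_j\le C$ for every $j<d$.

Suppose $r_0\le r\le\min\{j,d-j\}$. Let $p'$ be the prefix of $p$ at the node $t'=t_{j+r}$. The penalty $Y_{t',r}(p')$ occurs in $\Phi(p')$ with coefficient 1, so it is at most 1. Also $a_i\le a_i(p')$ for $i<j-r$, and $a_j\le g_{j,t'}(z_j)$. Hence
$$\Big(\sum_{i<j-r}a_i\Big)\,a_j\le K\beta^{-r}. \tag{8}$$

If $\sum_ia_i<K/2$, we are done. Otherwise let $j_0$ be least with $\sum_{i<j_0}a_i\ge K/2$. This sum is at most $K/2+C$.

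For $j_0\le j<d$, put $r=\min\{j-j_0,\ d-j\}$. If $r\ge r_0$, then (8) gives $a_j\le2\beta^{-r}$. Each value of $r$ arises from at most two indices $j$. Therefore
$$\mathrm{load}(p)\le K/2+C+2r_0C+4\sum_{r\ge0}\beta^{-r}=K.$$

**Claim 2.** If $p$ is a good position at an inner node and $\mathrm{load}(p)\le K$, then some move makes both $p_0$ and $p_1$ good.

Let $p$ be at a node $u$ of depth $j$. Each pair $(t,r)$ counted in $\Phi(p_0)+\Phi(p_1)$ either is counted in $\Phi(p)$ or has $|t|=j+2r$. So for a random move,
$$\mathbb E[\Phi(p_0)+\Phi(p_1)]\le\frac{\Phi(p)+\Psi}{\beta},\qquad
\Psi=\sum_{r\ge r_0}\ \sum_{|t|=j+2r}\beta^{2r}\,\mathbb E[Y_{t,r}\mid p],$$
where $t$ ranges over the descendants of $u$.

We bound $\Psi$. For $v\in W_i(p)$, put $\nu(v)=\ell_{u_i}(v)$, so that $\nu(W(p))\le K$. Fix $t$ of depth $j+2r$. In any extension of $p$ to $t$, the factor $\sum_{i<j}a_i$ of $Y_{t,r}$ is at most
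$$G_t=\sum_{v\in W(p)}\nu(v)\prod_{j\le i<j+2r}\mathbf 1\big[v\in\overline V_{t_i}^{c_i}(b_i)\big].$$
The variable $G_t$ depends only on the new coarse indices. It is therefore independent of $g_{j+r,t}(z_{j+r})$. The latter has expectation $(T^rg_{j+r,t})(z_j)$, which is at most $2\varepsilon^r$ because $z_j\notin\mathrm{Bad}(u)$.

The coarse indices are independent. Applying (S5) once at each of the $2r$ levels gives
$$\sum_{|t|=j+2r}\mathbb EG_t\le\beta^{2r}K.$$
Consequently
$$\Psi\le\sum_{r\ge r_0}\beta^{2r}\cdot\frac{\beta^r}{K}\cdot\beta^{2r}K\cdot2\varepsilon^r\le\delta.$$

Since $z_j$ fails condition 3, the event $z_{j+1}\notin\mathrm{Bad}(u0)\cup\mathrm{Bad}(u1)$ has probability at least $1-\delta$. Conditioned on this event, the expectation of $\Phi(p_0)+\Phi(p_1)$ is at most
$$\frac{1+\delta}{\beta(1-\delta)}=1.$$
So some move makes both positions good. ∎

## 6. Proof of Theorem 1

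Build the hierarchy and compute $L=O(k\log k)$.

### Likelihoods

For an inner node $u$, an edge $e\ni v$ and an assignment $x$, define
$$q_{u,e}(v;x)=\frac{\#\{\text{tuples of }R_e\text{ that agree with }x\text{ on all }v'\in e\text{ with }v'\le_uv\}}{\#\{\text{tuples of }R_e\text{ that agree with }x\text{ on all }v'\in e\text{ with }v'<_uv\}},$$
with $0/0=0$. Average these ratios:
$$\pi_u(v;x)=\sum_{e\ni v}\frac{s_u(e)}{y_u(v)}\,q_{u,e}(v;x).$$
This number depends only on the values of $v$ and of its $<_u$-earlier neighbors. When the latter are fixed, its sum over the values of $v$ is at most 1.

For a position $p$ at $t$, the *likelihood* of an assignment $\alpha$ to $W(p)$ is
$$\Pi_p(\alpha)=\prod_j\ \prod_{v\in W_j(p)}\pi_{t_j}(v;\alpha).$$
By Lemma 8(b), each factor depends only on $v$ and on variables earlier in the list of $p$. Define the table
$$\mathrm{Tab}(p)=\{\alpha:\Pi_p(\alpha)\ge N^{-L}\}.$$

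For each prefix of the list, the partial products sum to at most 1 over all assignments to that prefix. So at most $N^L$ of them reach $N^{-L}$. Partial products never increase along the list. We can therefore compute $\mathrm{Tab}(p)$ by adding one variable at a time and deleting the assignments that fall below $N^{-L}$. This takes time $N^L\|I\|^{O(1)}$ in exact rational arithmetic.

**Lemma 10.** For every solution $x$ there is a plan such that $x|_{W(p)}\in\mathrm{Tab}(p)$ at each of its positions $p$.

*Proof.* Put $h_{u,e}(v)=-\log_Nq_{u,e}(v;x)$. The product of the ratios over $v\in e$ telescopes to $1/|R_e|$. Hence $\sum_{v\in e}h_{u,e}(v)\le1$, and $h$ is a cost system. Concavity of the logarithm gives $-\log_N\pi_u(v;x)\le\ell_u(v)$. Therefore
$$\Pi_p(x|_{W(p)})\ge N^{-\mathrm{load}(p)}. \tag{9}$$
Now apply Lemma 9. ∎

### The circuit

For each position $p$ and each $\alpha\in\mathrm{Tab}(p)$, create a gate $G(p,\alpha)$ over the variables $U(p)$. At a leaf it contains just the empty assignment. At an inner node it is the union of the products
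$$\{\alpha_0|_{U(p)\cap S}\}\times G(p_0,\alpha_0)\times G(p_1,\alpha_1).$$
The union ranges over all moves from $p$, with $S$ the separator of the move, and over all $\alpha_0\in\mathrm{Tab}(p_0)$ and $\alpha_1\in\mathrm{Tab}(p_1)$ such that:

* $\alpha,\alpha_0,\alpha_1$ agree pairwise on their common variables;
* their union satisfies every constraint whose scope lies in $W(p)\cup S$.

By (5), these products are well formed. The output is the union of $G(p,\emptyset)$ over the root positions $p$. The construction takes time $N^{3L}\|I\|^{O(1)}$.

*Soundness.* We show, from the leaves up, that if $x\in G(p,\alpha)$, then $\alpha\cup x$ satisfies every constraint whose scope $e$ meets $U(p)$. By Lemma 8(a), $\alpha\cup x$ is defined on all of $e$. At a leaf there is nothing to prove. Otherwise, let $x$ come from a product as above, with parts $x_c\in G(p_c,\alpha_c)$.

* Suppose $e$ meets some $U(p_c)$. By induction, $\alpha_c\cup x_c$ satisfies $R_e$. By (5) and the agreement condition, this assignment coincides with $\alpha\cup x$ wherever both are defined. In particular they coincide on $e$.
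* Otherwise $e\subseteq W(p)\cup(U(p)\cap S)$, and the constraint was checked directly.

At the root $U=V$, so every assignment in the output is a solution.

*Completeness.* Given a solution $x$, take the plan from Lemma 10. Restrictions of $x$ pass every check. By induction from the leaves, $x|_{U(p)}\in G(p,x|_{W(p)})$ at each position of the plan. So $x$ is in the output.

Finally, one bottom-up pass decides whether the output is empty. ∎

## 7. Proof of Theorem 3

**(a)** To project a variable away, replace its inputs by the set containing only the empty assignment. To test whether a partial assignment extends to an answer, replace the inputs that contradict it by $\emptyset$ and test for emptiness. Backtracking with this test enumerates the answers with polynomial delay.

Encoding domain values in binary turns the projected circuit into a Boolean circuit in decomposable negation normal form (DNNF), with one model per answer. Counting the models of a DNNF circuit has an FPRAS, by Meel and de Colnet [18].

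**Plans give tree decompositions.** Parts (b) and (c) use the following construction. Fix a plan. At an inner node with position $p$ and separator $S$, let the bag consist of $U(p)\cap S$ and all vertices outside $U(p)$ that have a neighbor in $U(p)$. By Lemma 8(a) and (5), this bag lies in $W(p)\cup W(p_0)$.

Each vertex $v$ belongs to $U(p)\cap S$ at exactly one node $\tau(v)$. By (S1), adjacent vertices have nodes on a common root-to-leaf path. The bags containing $v$ are the one at $\tau(v)$ and those on the downward paths from $\tau(v)$ to the nodes $\tau(v')$ of its neighbors. So they form a subtree. An edge $e$ is contained in the bag at the deepest $\tau(v)$ with $v\in e$. Thus the bags form a tree decomposition.

**(b)** Let $\varphi$ be an edge-dominated polymatroid. Define
$$h_{u,e}(v)=\varphi(\{v'\in e:v'\le_uv\})-\varphi(\{v'\in e:v'<_uv\}).$$
This is a cost system. Take the plan from Lemma 9.

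Add the vertices of $W(p)$ in list order. By Lemma 8(b) and submodularity, adding $v\in W_j(p)$ increases $\varphi$ by at most $h_{t_j,e}(v)$, for every $e\ni v$. The increase is therefore at most $\ell_{t_j}(v)$. So $\varphi(W(p))\le L$, and $\varphi$ is at most $2L$ on every bag.

**(c)** We partition the relations by degrees, as in [10, 17]. For a tuple $x\in R_e$, round each number $-\log_Nq_{u,e}(v;x)\in[0,1]$ up to a multiple of $1/|V|$. Call the resulting vector, indexed by $u$ and $v\in e$, the *type* of $x$.

Choosing one type for every edge defines a subinstance. The number of subinstances is bounded by a computable function of $H$, and their solution sets partition that of $I$.

Fix a subinstance with nonempty relations. For each $u$ and $e$, the rounded numbers sum to at most 2, so their halves form a cost system. Find a plan with loads at most $L$ by exhaustive search, in time depending only on $H$.

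By (9), with likelihoods still computed from $I$, *every* solution $x$ of the subinstance has $\Pi_p(x|_{W(p)})\ge N^{-2L}$ at every position of this one plan. So for each bag we can list at most $N^{4L}$ assignments that include the restrictions of all these solutions. Filter each list by the constraints of the subinstance that lie inside the bag. The join of the lists is then exactly the solution set of the subinstance. Count it by the usual dynamic program on the tree decomposition, and sum over the subinstances. ∎

## 8. Grounding epistemic logic programs

We use the function-free programs and the semantics of [5]. A rule has a disjunctive head. Its body consists of positive atoms, negated atoms and possibly negated epistemic literals. Rules are *safe*: each variable occurs in a positive body atom. Ordinary answer set programs are a special case.

We need two features of the semantics. First, for a set $\mathcal W$ of ground literals, the reduct $P^{\mathcal W}$ replaces each epistemic literal by an ordinary literal or a truth constant, according to what $\mathcal W$ says about its atom. Second, $\mathcal W$ is a *world view* if $P^{\mathcal W}$ has answer sets and $\mathcal W$ consists of exactly the literals true in all of them.

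The set $\mathrm{At}$ of *possible atoms* is the least set that contains the head atoms of every ground instance whose positive body atoms lie in $\mathrm{At}$. Such instances are called *relevant*. We use two parameters:

* $N\ge2$ bounds $|\mathrm{At}|$ and the numbers of distinct heads (as sequences of atoms) and distinct body literals in relevant instances.
* $k\ge2$ bounds, for each rule, the adaptive width of two hypergraphs. Their edges are the nonempty variable sets of the positive body atoms, and of all body literals, respectively.

**Theorem 4.** In time $N^{O(k\log k)}|P|^{O(1)}$ one can compute a ground program $P'$ whose world views correspond bijectively to those of $P$. Corresponding world views agree on $\mathrm{At}$. If $P$ is normal, or Horn, then so is $P'$.

*Proof.* Every answer set of every $P^{\mathcal W}$ lies in $\mathrm{At}$, because its intersection with $\mathrm{At}$ is still a model of its Gelfond–Lifschitz (GL) reduct. The same is true after deleting the irrelevant instances, and those instances hold in every subset of $\mathrm{At}$. So only relevant instances matter.

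Compute $\mathrm{At}$ in at most $N+1$ rounds. In each round, evaluate each positive body over the atoms found so far, and enumerate its projection onto the head variables as in Theorem 3(a). Each such projection has at most $N$ elements. Afterwards, compute in the same way the instances of each body literal that occur in relevant rule instances.

For each rule and each of its relevant ground heads $hd$, form a CSP with one constraint per body literal $\psi$. The scope of this constraint consists of the variables of $\psi$ and a new variable $x_\psi$. Its tuples are the computed instances of $\psi$ that are compatible with $hd$, and $x_\psi$ names the instance. The solutions are exactly the relevant instances of the rule with head $hd$. The adaptive width is at most $k$, since each enlarged edge can be attached to a tree decomposition as a leaf bag.

Apply Theorem 1. As in rule decomposition [4], we use auxiliary atoms, here one fresh atom $a_g$ for each gate $g$. The program $P'$ has the following rules:

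* $a_g\leftarrow a_{g_1},\dots,a_{g_n}$ for a product gate $g$ with children $g_1,\dots,g_n$;
* $a_g\leftarrow a_{g_i}$ for each child $g_i$ of a union gate $g$;
* $a_g\leftarrow\psi'$ for an input $x_\psi\mapsto\psi'$;
* the fact $a_g$ for every other nonempty input;
* $hd\leftarrow a_{\mathrm{out}}$ for the output gate.

Fix any truth values for the body literals. By induction, $a_g$ is derivable exactly when some assignment computed by $g$ names only true literals. So $a_{\mathrm{out}}$ is derivable exactly when some relevant instance of the rule with head $hd$ has a true body.

Fix $\mathcal W$ and a set $M$ of original atoms. Let $R$ and $R'$ be the GL-reducts, with respect to $M$, of the relevant part of $P^{\mathcal W}$ and of $P'^{\mathcal W}$. This is well defined because gate atoms are never negated. For $M'\subseteq M$, let $\mathrm{ext}(M')$ be $M'$ together with the gate atoms derivable from it by the gate rules of $R'$.

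If $M'$ is a model of $R$, then $\mathrm{ext}(M')$ is a model of $R'$. Conversely, if a model of $R'$ has original part $M'$, then it contains $\mathrm{ext}(M')$, and $M'$ is a model of $R$. Since ext is monotone, $M\mapsto\mathrm{ext}(M)$ is a bijection between the answer sets of $P^{\mathcal W}$ and those of $P'^{\mathcal W}$.

Gate atoms occur in no epistemic literal, and original atoms absent from $P'$ are false in every answer set. So this bijection induces the claimed bijection of world views. ∎

**Complexity.** Suppose that the variables of each head, and of each negated or epistemic literal, occur together in a positive body atom whose predicate is defined by facts only. Then $N$ is polynomial in $|P|$. For fixed $k$ and arbitrary arity, world-view existence therefore has the same complexity as for ground programs [5]: it is $\Sigma_3^p$-complete, and $\Sigma_2^p$-complete for normal programs. Counting world views reduces parsimoniously to the ground case.

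**The width condition is optimal.** A set of facts together with one Horn rule $\mathit{goal}\leftarrow\mathit{body}$ expresses any CSP with the hypergraph of that body. Ground Horn programs can be evaluated in polynomial time. So by Fact A, unless FPT = W[1], a grounder as in Theorem 4 with running time polynomial in $N$ and $|P|$ exists for no recursively enumerable class of body hypergraphs of unbounded submodular width.

## 9. Limitations

The constants in Theorem 1 are very large, and for a single fixed query the exponents of [1, 2] are better. The gain is the polynomial dependence on the query.

Our circuits can represent a solution more than once, so exact counting in polynomial time remains open. Corollary 2 classifies hypergraph classes, as in Marx's question. It does not cover classes of queries that have bounded width only after passing to their cores.

## References

1. M. Abo Khamis, H. Chen. *Jaguar*, arXiv:2603.13624; *Guanaco*, arXiv:2610.05440, 2026.
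2. M. Abo Khamis, H. Q. Ngo, D. Suciu. *PANDA: Query evaluation in submodular width.* TheoretiCS, 2025; *PANDAExpress*, 2025.
3. C. Berkholz, H. Vinall-Smeeth. *Factorised representations of join queries: tight bounds and a new dichotomy.* arXiv:2503.20438.
4. M. Bichler, M. Morak, S. Woltran. *lpopt: A rule optimization tool for answer set programming.* LOPSTR 2016.
5. T. Eiter, J. K. Fichte, M. Hecher, S. Woltran. *Epistemic logic programs: non-ground and counting complexity.* IJCAI 2024; extended version, arXiv, 2025.
6. J. Focke, L. A. Goldberg, M. Roth, S. Živný. *Approximately counting answers to conjunctive queries with disequalities and negations.* arXiv:2103.12468.
7. M. Grohe. *The complexity of homomorphism and constraint satisfaction problems seen from the other side.* J. ACM 54, 2007.
8. M. Grohe, D. Marx. *Constraint solving via fractional edge covers.* ACM Trans. Algorithms 11, 2014.
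9. S. Hoory, N. Linial, A. Wigderson. *Expander graphs and their applications.* Bull. AMS 43, 2006.
10. M. Joglekar, C. Ré. *It's all a matter of degree.* Theory Comput. Syst. 62, 2018.
11. V. Korchemna, D. Lokshtanov, S. Saurabh, V. Surianarayanan, J. Xue. *Efficient approximation of fractional hypertree width.* FOCS 2024.
12. M. Krishnakumar, M. Roth. *The fine-grained complexity of counting hypergraph motifs.* arXiv:2607.05040, 2026.
13. M. Lanzinger. *FPT iff PTIME for homomorphism problems on sparse-incidence and bounded-independence patterns.* arXiv:2609.21840, 2026.
14. T. Leighton, S. Rao. *Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms.* J. ACM 46, 1999.
15. D. Marx. *Approximating fractional hypertree width.* ACM Trans. Algorithms 6, 2010.
16. D. Marx. *Tractable structures for constraint satisfaction with truth tables.* Theory Comput. Syst. 48, 2011.
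17. D. Marx. *Tractable hypergraph properties for constraint satisfaction and conjunctive queries.* J. ACM 60, 2013.
18. K. S. Meel, A. de Colnet. *#CFG and #DNNF admit FPRAS.* arXiv:2406.18224.
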